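\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\H{\mathbb{H}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\A{\mathbb{A}}
\def\hR{\widehat{\mathbb{R}}}
\def\cA{\mathcal{A}}
\def\cF{\mathcal{F}}
\def\cN{\mathcal{N}}
\def\cT{\mathcal{T}}
\def\e{\varepsilon}
\def\ii{\mathrm{i}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}

\begin{document}

\title{\bf Gaussian free fields coupled with the Dyson superprocess\\
and the scaling limit of Loewner trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Healey and Menon embedded critical Galton--Watson trees in the upper
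half-plane by a Loewner equation driven by a branching log-gas.
They showed that limit points of the driving measure solve a martingale
problem, which defines the Dyson superprocess, and suggested that the
embedded trees could converge to an embedding of the continuum random tree.
We prove that the martingale problem has a unique solution, and that this
solution is singular at almost every time.
We then couple its Loewner chain with a Gaussian free field (GFF).
When the Loewner weight of a particle equals the strength of the repulsion,
the coupling determines the Hausdorff scaling limit of the embedded trees.
The limit is not a tree. It is an SLE(4) bubble filled with a first passage
set of the GFF, that is, with a critical Brownian loop-soup cluster.
\end{abstract}

\section{Introduction}

This work starts from the branching Loewner evolution of Healey and Menon
\cite{HM25}, a model of conformal growth with a prescribed genealogy.
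Fix $\e>0$ and let finitely many particles on $\R$ move according to
\begin{equation}
\frac{dx_i}{dt}=\sum_{j\ne i}\frac{\e}{x_i-x_j}.
\label{gas}
\end{equation}
After an exponential lifetime of mean $\e$, a particle either disappears or
is replaced by two particles at its position, each with probability $1/2$.
(The flow \eqref{gas} is well defined from coinciding positions. It
separates the particles at once and has no later collisions.)
The measure $\mu^\e_t=\e\sum_i\delta_{x_i(t)}$ is used to drive the Loewner
equation in the upper half-plane $\H$,
\begin{equation}
\partial_t g_t(z)=S_{\mu_t}(g_t(z)),\quad g_0(z)=z,
\qquad S_\mu(\xi):=\int\frac{\mu(dx)}{\xi-x}.
\label{LE}
\end{equation}
The population dies out, and we write $\cT^\e$ for the final hull.
It is proved in \cite{HM25} that the hull grown from one ancestor is an
embedding of its genealogical tree.

Healey and Menon also proved tightness of the driving measures as $\e\to0$
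and found a martingale problem for the limit points.
Write $\mu(f)=\int f\,d\mu$ and
\[
\cA(\mu,f):=\frac12\iint\frac{f'(x)-f'(y)}{x-y}\,\mu(dx)\mu(dy).
\]

\begin{df}
A Dyson superprocess is a weakly continuous adapted process
$(\mu_t)_{t\ge0}$ of finite measures on $\R$ such that, for each
$f\in C_b^2(\R)$,
\begin{equation}
M_t(f):=\mu_t(f)-\mu_0(f)-\int_0^t\cA(\mu_a,f)\,da
\label{MP}
\end{equation}
is a local martingale with $d\langle M(f)\rangle_t=\mu_t(f^2)\,dt$.
\end{df}

Other positive constants in front of the drift and the quadratic variation
are removed by rescaling mass and time. If $\mu_t$ had a density $\rho_t$,
then \eqref{MP} would formally be the equation
\begin{equation}
\partial_t\rho+\partial_x\Big(\rho\ \mathrm{p.v.}\!\int
\frac{\rho(y)\,dy}{x-y}\Big)=\sqrt{\rho}\,\dot W
\label{SPDE}
\end{equation}
with a space-time white noise $\dot W$.

To our knowledge, three questions about this model have remained open.
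Is the solution of \eqref{MP} unique? Does it have a density?
And what is the geometric limit of the hulls?
On the last question, it is suggested in \cite[Section 1.9]{HM25} that the
limit could be an embedding of the continuum random tree (CRT).
The first two questions have the following answer.

\begin{thm}\label{thm:A}
Let $\mu_0$ be a nonzero finite measure with compact support.
There is a Dyson superprocess starting from $\mu_0$, and its law is unique.
Almost surely, $\mu_t$ is singular with respect to Lebesgue measure for
almost every $t$.
\end{thm}

In particular, \eqref{SPDE} cannot be read as an equation for the density
of $\mu_t$.

For the third question we use an idea of Katori and Koshida \cite{KK21}.
Extending the single-curve couplings of \cite{Dub09,SS13,MS16}, they showed
that a Loewner chain in which $N$ slits grow simultaneously is coupled with
a Gaussian free field (GFF) when it is driven by a suitable log-gas.
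The repulsion cancels the drift of a harmonic observable, and the quadratic
variation of that observable equals the decrease of the Green's function.
Their observable is the logarithmic potential of the particles, and their
noise is the Brownian motion of the particles.
We find the same two properties for the Poisson integral of $\mu_t$, with
the noise now coming from births and deaths.

This observable is nonnegative and vanishes at extinction. The chain should
therefore explore the set of points joined to the boundary by paths on which
the GFF is nonnegative. That set was constructed by Aru, Lupu and
Sep\'ulveda \cite{ALS20a} and is called the \emph{first passage set} (FPS).
We write $\A(D,u)$ for the FPS of a GFF on $D$ with boundary values $u$.
Its definition, and that of the SLE(4) bubble, are recalled in
Section~\ref{sec:GFF}. Put $\hR=\R\cup\{\infty\}$. Closed sets are compared
in the Hausdorff metric of the Riemann sphere.
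For a single tree, our main result (Theorem~\ref{thm:main}) reads as follows.

\begin{thm}\label{thm:B}
Start from one particle at the origin, condition its genealogical tree to
have $n$ leaves, and take $\e=(2n)^{-1/2}$. Then, as $n\to\infty$,
\[
\cT^\e\cup\hR\ \longrightarrow\ \A(U,\pi)\cup\hR\qquad\text{in law}.
\]
Here $U$ is the Jordan domain enclosed by an SLE(4) bubble of half-plane
capacity one, and the FPS is sampled conditionally on $U$.
\end{thm}

By \cite{ALS20b}, $\A(U,\pi)$ has the law of the closure of a critical
Brownian loop-soup cluster with outer boundary $\partial U$, and it has
Hausdorff dimension two. It contains the Jordan curve $\partial U$.
So for the model \eqref{gas}--\eqref{LE} the limit is not an embedding of
the CRT. The family of models in \cite{HM25} is larger, and
Remark~\ref{rem:scope} says what we do and do not prove for the rest of it.

Convergence of the driving measures is not enough for
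Theorem~\ref{thm:B}. The limiting chain disconnects open sets from infinity,
and the discrete tree could go on growing inside the corresponding fjords
without affecting the limiting driving measure. We show that the observable
tends to zero at a point which is being disconnected
(Lemma~\ref{lem:zero}), and that the tree hardly grows near a point where
the observable is small (Lemma~\ref{lem:fjord}).

Section~\ref{sec:gas} treats the driving measures and proves
Theorem~\ref{thm:A}. Section~\ref{sec:LE} proves Hausdorff convergence of
the hulls. Section~\ref{sec:GFF} states the known results on the GFF that
we need, and Section~\ref{sec:coupling} constructs the coupling and
identifies the limit.

\section{Branching Log-Gases and the Dyson Superprocess}\label{sec:gas}

\subsection{Conditioning on the total mass}

Let $\mu$ be a Dyson superprocess with $\mu_0$ as in Theorem~\ref{thm:A}.
Its total mass is a Feller diffusion, which dies at a finite time $T$.
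We use the \emph{capacity time} $s=\int_0^t\mu_a(1)\,da$ and put
\[
\zeta=\int_0^T\mu_a(1)\,da,\qquad Z_s=\mu_t(1),\qquad
p_s=\mu_t/\mu_t(1)\quad(s<\zeta).
\]
Then $Z$ is a standard Brownian motion stopped at its first zero $\zeta$.
By conditioning on $Z$ we can treat forests and conditioned trees together.

\begin{df}
A pair $(Z,p_0)$ is admissible if $Z$ is a continuous function on
$[0,\infty)$, positive on $(0,\zeta)$ and zero on $[\zeta,\infty)$ for some
$\zeta\in(0,\infty)$, and $p_0$ is a compactly supported probability
measure, with $p_0=\delta_0$ if $Z_0=0$.
A $(Z,p_0)$-process is a continuous adapted process $(p_s)_{0\le s<\zeta}$
of probability measures such that, for $f\in C_b^2(\R)$,
\[
\cN_s(f):=p_s(f)-p_0(f)-\int_0^s\cA(p_a,f)\,da
\]
is a martingale with
\begin{equation}
d\langle\cN(f)\rangle_s=Z_s^{-2}\{p_s(f^2)-p_s(f)^2\}\,ds.
\label{FV}
\end{equation}
\end{df}

The next lemma follows Perkins' disintegration of super-Brownian motion
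into Fleming--Viot processes \cite{Per92}.

\begin{lem}\label{lem:dis}
For a Dyson superprocess, the conditional law of $p$ given $Z$ is that of a
$(Z,p_0)$-process.
\end{lem}

\begin{proof}
Apply It\^o's formula to $\mu_t(f)/\mu_t(1)$. The two second-order terms
cancel, and
\[
d\cN(f)=Z^{-1}\{dM(f)-p(f)\,dM(1)\}.
\]
This gives \eqref{FV} and $\langle\cN(f),Z\rangle=0$.
Since $\cN(f)$ is bounded on bounded intervals, it extends to a continuous
martingale stopped at $\zeta$, in the time-changed filtration $(\cF_s)$.
A bounded functional $\Psi$ of $Z$ is a constant plus a stochastic integral
against $Z$. Hence $\E[\Psi|\cF_s]\,\cN_s(f)$ is a martingale.
This says that $\cN(f)$ is a martingale in $(\cF_s\vee\sigma(Z))$.
Its quadratic variation is a pathwise quantity and is unchanged.
\end{proof}

\begin{prop}\label{prop:unique}
Let $p$ be a $(Z,p_0)$-process and $s<\zeta$. The law of $(p_a)_{a\le s}$
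is determined by $p_0$ and $Z|_{[0,s]}$.
\end{prop}

\begin{proof}
The function $f_R(x)=R\cosh x/(R+\cosh x)$ increases with $|x|$ and
satisfies $|f_R''|\le3f_R$. Therefore $|\cA(p,f_R)|\le3p(f_R)$.
Gronwall's lemma and $R\to\infty$ give
\begin{equation}
\E\,p_s(\cosh)\le e^{3s}p_0(\cosh).
\label{cosh}
\end{equation}
By Jensen's inequality, all moments of $m_k(s):=p_s(x^k)$ are bounded on
$[0,\zeta)$. By truncation, the martingale problem extends to polynomials
on compact subintervals of $(0,\zeta)$. We have $m_0=1$ and
$\cA(p,x^k)=\frac k2\sum_{i+j=k-2}m_im_j$.

Let $\Pi=m_{k_1}\cdots m_{k_n}$ with all $k_i\ge1$, and call $\sum k_i$ its
degree. By It\^o's formula,
\[
d\Pi=\Big\{-\binom n2Z_s^{-2}\,\Pi+Z_s^{-2}\,\Pi_1+\Pi_2\Big\}ds
+d(\text{martingale}).
\]
Here $\Pi_1$ is a sum of monomials of the same degree with $n-1$ factors,
and $\Pi_2$ is a combination of monomials of lower degree.
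We use induction on the degree and, for fixed degree, on $n$.
The difference $\Delta(s)$ between the values of $\E\,\Pi(s)$ for two
solutions satisfies $\Delta'=-\binom n2Z^{-2}\Delta$, so $|\Delta|$ is
nonincreasing. Continuity at $0$ and \eqref{cosh} give $\Delta(0+)=0$.
Thus $\Delta=0$. The same induction shows that, for $0<s<s'$,
$\E[\Pi(s')|\cF_s]$ is a polynomial in the $m_k(s)$ whose coefficients
depend only on $Z|_{[s,s']}$.

So all moments of the probability measure
$\E[p_{s_1}\otimes\cdots\otimes p_{s_n}]$ on $\R^n$ are determined.
This measure has exponential tails by \eqref{cosh}, and hence is itself
determined. It gives the joint moments of the bounded variables $p_a(f)$,
$f\in C_b(\R)$, and so their joint law.
\end{proof}

\subsection{Convergence of the particle system}

Let $W=(W_j)_{0\le j\le J}$ be the successive population sizes of the
particle system. This is a simple random walk stopped at its first zero.
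In the capacity time $s=\int_0^t\mu^\e_a(1)\,da$, and conditionally on $W$,
the system evolves as follows. Jumps occur at the first $J$ points of a
Poisson process of rate $\e^{-2}$. At each jump a uniformly chosen particle
is duplicated or removed, as $W$ prescribes. Let $N$ be the current
population size, $N^+$ the next one, and
$p^\e_s=N^{-1}\sum_i\delta_{x_i}$. Between jumps,
$dx_i/ds=N^{-1}\sum_{j\ne i}(x_i-x_j)^{-1}$, and so
\begin{equation}
\partial_s\,p^\e_s(f)=\cA(p^\e_s,f)-\frac1{2N}\,p^\e_s(f'').
\label{drift}
\end{equation}
A jump which involves the particle $x_i$ and has $N^+\ge1$ changes
$p^\e(f)$ by
\begin{equation}
\pm\{f(x_i)-p^\e(f)\}/N^+ .
\label{jump}
\end{equation}
This has mean zero over the choice of $i$.

We say that deterministic data $(W^\e,p_0^\e)$ \emph{approximate} an
admissible pair $(Z,p_0)$ if $\e^2J^\e\to\zeta$,
$\e W^\e_{\lfloor s/\e^2\rfloor\wedge J^\e}\to Z_s$ uniformly, and
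$p_0^\e\to p_0$ weakly with uniformly bounded supports.
Every admissible pair has such data.

\begin{prop}\label{prop:conv}
If the data approximate $(Z,p_0)$, then $p^\e$ converges in law, locally
uniformly on $[0,\zeta)$, to a $(Z,p_0)$-process.
\end{prop}

\begin{proof}
By the law of large numbers for the Poisson process, $\e N\to Z$ uniformly
in probability. For $f\in C_b^2$, the process $p^\e(f)$ has the bounded
drift \eqref{drift}. By \eqref{jump}, its martingale part has predictable
quadratic variation
\[
\int(\e N^+)^{-2}\{p^\e(f^2)-p^\e(f)^2\}\,ds .
\]
On a compact interval where $Z>0$, the integrand is bounded and the jumps
are $O(\e)$, with probability tending to one.
Also $p^\e(x^2)$ is a submartingale with drift $1-1/N$, so
\begin{equation}
\P\Big(\sup_{a\le s}p^\e_a(x^2)>\lambda\Big)
\le\{p^\e_0(x^2)+s\}/\lambda .
\label{doob}
\end{equation}
This gives compact containment. The usual criteria
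\cite[Section II.4]{Per02} now give tightness on such intervals, with
continuous limit points which solve the martingale problem there.
If $Z_0=0$, then \eqref{doob} also shows that $p^\e_s$ is uniformly close
to $\delta_0$ for small $s$, with high probability. Tightness and the
martingale property therefore extend to $s=0$.
The limit point is unique by Proposition~\ref{prop:unique}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}

\noindent\emph{Uniqueness.}
Lemma~\ref{lem:dis} and Proposition~\ref{prop:unique} determine the law of
$(Z,p)$. We recover $\mu_t=Z_sp_s$ by the time change $dt=ds/Z_s$.

\medskip\noindent\emph{Existence.}
Let $Z$ be a Brownian motion from $\mu_0(1)$ stopped at zero. Given $Z$,
let $p$ be the $(Z,p_0)$-process provided by Proposition~\ref{prop:conv}.
The conditional law of $p|_{[0,s]}$ depends only on $Z|_{[0,s]}$, so $Z$ is
still a stopped Brownian motion in the filtration of $(Z,p)$.
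Since $\cN(f)$ is a martingale given $Z$, it is a martingale in this
filtration and has zero covariation with $Z$.
Thus $Z_sp_s(f)$ has drift $Z_s\cA(p_s,f)\,ds$ and quadratic variation
$p_s(f^2)\,ds$. The time change gives \eqref{MP}.

\medskip\noindent\emph{Singularity.}
A direct computation gives
\begin{equation}
\cA\big(\mu,(\xi-\cdot)^{-1}\big)=-S_\mu(\xi)S'_\mu(\xi).
\label{burgers}
\end{equation}
So $S=S_{\mu_t}(x+\ii y)$ has drift $-SS'$, and
\[
d\langle S,S\rangle=-S'\,dt,\qquad
d\langle S,\bar S\rangle=y^{-1}|\Im S|\,dt .
\]
Take a real $F\in C_c^\infty(\C)$, apply It\^o's formula to $F(S)$, and
multiply by $y$. For fixed $t_0$ we obtain
\[
\E\int_0^{t_0}\Big\{\tfrac14\Delta F(S)\,|\Im S|
-\Re\big[\big(2S\,\partial F(S)+\partial^2F(S)\big)\,yS'\big]\Big\}dt=O(y).
\]
The integrand is uniformly bounded, because $y|S'|\le|\Im S|$.

Let $\rho_t$ be the density of the absolutely continuous part of $\mu_t$.
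At almost every $x$, the function $S_{\mu_t}$ has a finite nontangential
limit $S_t(x)$, with $|\Im S_t(x)|=\pi\rho_t(x)$.
At such $x$, Cauchy's estimate gives $yS'\to0$.
By Fubini's theorem and dominated convergence, for almost every $x$ the
locally finite measure
\[
\lambda_x=\E\int_0^{t_0}\rho_t(x)\,\delta_{S_t(x)}\,dt
\]
on $\C$ satisfies $\lambda_x(\Delta F)=0$ for all $F$.
By Weyl's lemma it is a harmonic function. It vanishes on $\H$, since
$\Im S\le0$, and so it vanishes everywhere.
Hence $\rho_t(x)=0$ for almost every $(x,t,\omega)$. \qed

\section{Branching Loewner Evolution}\label{sec:LE}

\subsection{The trace of a Loewner chain}

In capacity time, \eqref{LE} reads $\partial_sg_s=S_{p_s}(g_s)$.
For $z\in\H$ put $\eta_s(z)=\Im g_s(z)$. Let $\sigma_z$ be the time at
which $\eta_s(z)$ reaches $0$, or $\zeta$ if this does not happen earlier.
For $s<\zeta$, $g_s$ maps $D_s=\{z:\sigma_z>s\}$ conformally onto $\H$
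\cite[Chapter 4]{Law05}. For $s<\sigma_z$ define
\[
P_s^z(x)=\frac{\eta_s(z)}{|g_s(z)-x|^2},\qquad
v_s(z)=p_s(P_s^z),\qquad w_s(z)=p_s\big((P_s^z)^2\big).
\]
Let $r_s(z)=2\eta_s(z)/|g_s'(z)|$ be the conformal radius of $D_s$ at $z$.
Green's functions are normalized by
$G_\H(z,z')=\log|(z-\overline{z'})/(z-z')|$.
Differentiating the Loewner equation gives
\begin{equation}
\partial_s\eta_s=-v_s,\qquad \partial_s\log r_s=-2w_s,\qquad
\partial_sG_{D_s}(z,z')=-2p_s(P^z_sP^{z'}_s).
\label{had}
\end{equation}
Note also that $v_s\le1/\eta_s$, and that $v_s$ is positive and harmonic
on $D_s$.

Put $r_*(z)=\lim_{s\uparrow\sigma_z}r_s(z)$. If $r_*(z)>0$, let $O_z$ be
the component containing $z$ of the interior of $\bigcap_{s<\sigma_z}D_s$.
This is the Carath\'eodory limit of $(D_s,z)$, and its conformal radius at
$z$ is $r_*(z)$. Otherwise let $O_z=\emptyset$.
The \emph{trace} of the chain is the compact set
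\[
\Gamma=(\H\cup\hR)\setminus\bigcup_{z\in\H\cap\mathbb Q^2}O_z .
\]
The domain of $g_\zeta$ contains all $z$ with $\Im z>\sqrt{2\zeta}$, and it
equals $O_z$ for these $z$. Its complement in $\H$ has half-plane capacity
$\zeta$.

\subsection{The observable at a disconnection time}

In this subsection $p$ is a $(Z,p_0)$-process and $z\in\H$ is fixed.

\begin{lem}\label{lem:mart}
The process $v_s(z)$, $s<\sigma_z$, is a local martingale with
$d\langle v\rangle_s=Z_s^{-2}(w_s-v_s^2)\,ds$.
Almost surely it has a finite limit $v_*(z)$ at $\sigma_z$, and $r_*(z)>0$.
\end{lem}

\begin{proof}
By \eqref{burgers}, the drift of $S_{p_s}(\xi)$ is $-SS'$. Substituting
$\xi=g_s(z)$ adds $S'\partial_sg_s=SS'$, so the drift cancels.
(To justify the substitution, use Cauchy's formula on a fixed small circle
while $g_s(z)$ stays inside it, and apply the product rule.)
Taking imaginary parts and using \eqref{FV} gives the first claim.
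A nonnegative continuous local martingale converges and has finite total
quadratic variation. Since $Z$ is bounded,
\[
\int_0^{\sigma_z}w_s\,ds=\int_0^{\sigma_z}Z_s^2\,d\langle v\rangle_s
+\int_0^{\sigma_z}v_s^2\,ds<\infty .
\]
By \eqref{had}, this means $r_*(z)>0$.
\end{proof}

\begin{lem}\label{lem:zero}
Almost surely on $\{\sigma_z<\zeta\}$, we have $v_*(z)=0$.
\end{lem}

\begin{proof}
It suffices to work on $\{s_0<\sigma_z<s_1\}$ for fixed $0<s_0<s_1<\zeta$.

\emph{Step 1: an upper bound on a grid.}
For an integer $L\ge2$, let $\Lambda_L$ be the set of
$y\in\H\cap L^{-3}\mathbb Z^2$ with $|y|\le L^3$. It has $O(L^{12})$ points.
Call $(y,s)$ \emph{$L$-good} if $y\in\Lambda_L$,
$s_0<s<s_1\wedge\sigma_y$ and $r_s(y)\ge L^{-3}$.
For such a pair, \eqref{had} and Lemma~\ref{lem:mart} bound the quadratic
variation of $v(y)$ over $[s_0,s]$ by $C\log L$, with $C$ deterministic.
By the exponential martingale inequality and the Borel--Cantelli lemma,
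almost surely for all large $L$,
\[
|v_s(y)-v_{s_0}(y)|\le\sqrt L\quad\text{for every $L$-good }(y,s).
\]
Put $b=v_s(y)-2\sqrt L$. Then $v_a(y)\ge b$ for all $a\in[s_0,s]$.
Hence $b\le1/\eta_{s_0}(y)$, and also $(s-s_0)b\le\eta_{s_0}(y)$ by
\eqref{had}. It follows that
\begin{equation}
v_s(y)\le2\sqrt L+(s-s_0)^{-1/2}\quad\text{for every $L$-good }(y,s).
\label{grid}
\end{equation}

\emph{Step 2: a positive limit contradicts this bound.}
Suppose $v_*=v_*(z)>0$, and fix a large $L$.
Since $\eta_s=\eta_s(z)\to0$ and $v$ is bounded,
$\eta_s=O(\sigma_z-s)$. Since $\int w_s\,ds<\infty$, there are times
$s\uparrow\sigma_z$ along which $\eta_sw_s\to0$.

Let $I=\{x:|x-\Re g_s(z)|\le L\eta_s\}$. On $I$ we have
$P^z_s\ge\{(1+L^2)\eta_s\}^{-1}$. Along our times, therefore,
\[
p_s(P_s^z\mathbf 1_I)\le(1+L^2)\eta_sw_s\to0 .
\]
Let $y'=g_s^{-1}(\Re g_s(z)+\ii L\eta_s)$. Off $I$ we have
$P_s^{y'}\ge\frac L2P_s^z$. So we can choose
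$s\in((s_0+\sigma_z)/2,\sigma_z)$ with $v_s(y')\ge Lv_*/3$.

The hyperbolic distance from $z$ to $y'$ in $D_s$ is $\log L$.
The Koebe distortion theorem gives
\[
r_s(y')\ge r_*(z)L^{-2},\qquad |y'-z|\le r_0(z)L^2 .
\]
For large $L$ there is thus $y\in\Lambda_L$ with $|y-y'|\le L^{-3}$, and
$(y,s)$ is $L$-good. Harnack's inequality gives $v_s(y)\ge Lv_*/4$.
This contradicts \eqref{grid} for large $L$.
\end{proof}

Define
\[
Z_s^*=\max_{a\ge s}Z_a,\qquad \ell_s=\zeta-s,\qquad
\theta_s(z)=v_s(z)^2\{(Z^*_s)^2+\ell_s\}.
\]
If $\sigma_z=\zeta$, the second factor of $\theta_s$ tends to zero and $v$
is bounded. If $\sigma_z<\zeta$, the first factor tends to zero. Hence
\begin{equation}
\lim_{s\uparrow\sigma_z}\theta_s(z)=0\quad\text{a.s.}
\label{theta}
\end{equation}

\subsection{Growth of the discrete hull inside a fjord}

We use the same notation for the particle system with a deterministic walk
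$W$. Now $Z_s^*$ is $\e$ times the largest population size from time $s$
on, and $\ell_s$ is $\e^2$ times the number of remaining jumps. Both are
adapted, and $\ell_s$ is the conditional mean of the remaining duration.

\begin{lem}\label{lem:fjord}
Let $\theta\in(0,1)$ and $\tau=\inf\{s<\sigma_z:\theta_s(z)<\theta\}$. Then
\[
\E\Big[\Big(1-\frac{r_*(z)}{r_\tau(z)}\Big)\mathbf 1_{\tau<\sigma_z}\Big]
\le25\,\theta^{1/3}.
\]
Moreover, if $r_*(z)>0$, then $z\notin\cT^\e$ and $r_*(z)$ is the conformal
radius of $\H\setminus\cT^\e$ at $z$.
\end{lem}

\begin{proof}
Write $g_s(z)-x=\varrho e^{\ii\varphi}$, so that
$P^z_s(x)=\sin\varphi/\varrho$. Then
\[
\Im(g_s(z)-x)^{-3}=(4\sin^3\varphi-3\sin\varphi)/\varrho^3\le P^z_s(x)^3 .
\]
Also $P^z_s(x_i)\le Nv_s$ for each particle. Between jumps,
\eqref{drift} and \eqref{burgers} therefore give
\[
\partial_sv_s=\frac1N\,p^\e_s\big(\Im(g_s(z)-\cdot)^{-3}\big)\le v_sw_s .
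\]
By \eqref{had}, $v_s\sqrt{r_s}$ is nonincreasing between jumps.
By \eqref{jump}, the relative change of $v$ at a jump with $N^+\ge1$ lies
in $[-1,1]$, has mean zero, and has variance $(w-v^2)/(N^+v)^2$.
Before the last jump we have $N=1$, so $w=v^2$.

Condition on $\cF_\tau$, on the event $\tau<\sigma_z$.
Put $Y_s=v_s(r_s/r_\tau)^{1/2}$ for $s\ge\tau$, frozen at its left limit at
$\sigma_z$. By the above, $Y$ is a nonnegative supermartingale.
We have $\sqrt{1+x}\le1+x/2-x^2/12$ for $|x|\le1$, jumps occur at rate
$\e^{-2}$, and $\e N^+\le Z^*_\tau$. So the drift of $\sqrt Y$ is at most
\[
-\frac1{12(Z^*_\tau)^2}\,Y_s^{-3/2}\,\frac{r_s}{r_\tau}\,(w_s-v_s^2),
\]
and consequently
\begin{equation}
\E\int_\tau^{\sigma_z}Y_s^{-3/2}\frac{r_s}{r_\tau}(w_s-v_s^2)\,ds
\le12(Z^*_\tau)^2\sqrt{v_\tau}.
\label{sqrt}
\end{equation}
On the other hand, \eqref{had} gives
\[
1-\frac{r_*}{r_\tau}=2\int_\tau^{\sigma_z}\frac{r_s}{r_\tau}(w_s-v_s^2)\,ds
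+2\int_\tau^{\sigma_z}Y_s^2\,ds .
\]
For $L\ge1$, the event $\{\sup Y>Lv_\tau\}$ has probability at most $1/L$.
Using \eqref{sqrt} on its complement, we get
\[
\E[1-r_*/r_\tau]\le L^{-1}+24L^{3/2}v_\tau^2(Z^*_\tau)^2
+2L^2v_\tau^2\ell_\tau\le L^{-1}+24L^2\theta .
\]
Take $L=\theta^{-1/3}$.

For the last claim, suppose $r_*>0$. The quantity $v\sqrt r$ at most
doubles at each of the finitely many jumps, so $v$ is bounded.
Hence $\eta_s\le C|g_s(z)-x_i|^2$ for all $i$, with a random $C$.
Just before $\sigma_z$ the particles are uniformly separated and have
bounded speeds. Thus $\partial_s|g_s(z)-x_i|^2=2/N+o(1)$ when
$g_s(z)-x_i$ is small, and $g_s(z)$ stays away from the particles.
Then $\partial_s\log\eta_s$ is bounded, so $z$ is never absorbed.
\end{proof}

\subsection{Hausdorff convergence}

\begin{prop}\label{prop:haus}
Let $\Gamma$ be the trace of the chain driven by a $(Z,p_0)$-process.
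\begin{enumerate}
\item[(i)] For any data approximating $(Z,p_0)$, we have
$\cT^\e\cup\hR\to\Gamma$ in law, jointly with $p^\e\to p$.
\item[(ii)] Almost surely $\Gamma$ is connected and has zero area. For each
$z\in\H$, almost surely $O_z$ is the component of $\H\setminus\Gamma$
containing $z$.
\item[(iii)] The law of $\Gamma$ is continuous along admissible pairs such
that $Z^k\to Z$ uniformly, $\zeta^k\to\zeta$, and $p_0^k\to p_0$ weakly
with uniformly bounded supports.
\end{enumerate}
\end{prop}

\begin{proof}
By Skorokhod's theorem, assume that $p^\e$ and the rescaled Poisson
processes converge almost surely. The Loewner equation is continuous in its
driving measure. So for $s<\sigma_z$ we have $(D^\e_s,z)\to(D_s,z)$ in the
sense of Carath\'eodory, $r^\e_s(z)\to r_s(z)$, and
$\theta^\e_s(z)\to\theta_s(z)$.

We first show that
\begin{equation}
r_*^\e(z)\to r_*(z)\quad\text{in probability}.
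\label{rconv}
\end{equation}
Monotonicity in $s$ gives $\limsup r^\e_*\le r_*$.
Fix $\theta\in(0,1)$. By \eqref{theta} there is a random $s<\sigma_z$ with
$\theta_s<\theta$. The stopping time $\tau^\e$ of Lemma~\ref{lem:fjord} is
then at most $s$ for small $\e$, so
$\liminf r^\e_{\tau^\e}\ge r_s\ge r_*$.
For $c\in(0,1/2)$, that lemma and Markov's inequality give
\[
\limsup_{\e\to0}\P\big(r^\e_*<(1-2c)r_*\big)\le25\,\theta^{1/3}/c .
\]
Letting $\theta\to0$ proves \eqref{rconv}.

Every sequence $\e\to0$ has a subsequence along which \eqref{rconv} holds
almost surely for all rational $z$. Let $F$ be any Hausdorff limit point of
$\cT^\e\cup\hR$ along it, and let $z$ be rational.
Since $r_*(z)>0$, Lemma~\ref{lem:fjord} and Koebe's theorem give
$z\notin F$. The component $V$ of $\H\setminus F$ containing $z$ is the
Carath\'eodory limit of $(\H\setminus\cT^\e,z)$, so its conformal radius at
$z$ is $r_*(z)$. Since $\H\setminus\cT^\e\subset D^\e_s$, we have
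$V\subset D_s$ for all $s<\sigma_z$. Thus $V\subset O_z$.
The two domains have the same conformal radius, so $V=O_z$ by the Schwarz
lemma. Every component of $\H\setminus F$ contains a rational point, and
hence $F=\Gamma$. This proves (i).

The set $\Gamma$ is connected as a limit of connected compact sets.
Adding a given $z$ to the rational points in the above argument proves the
last assertion of (ii). Fubini's theorem then shows that the area is zero.

For (iii), use (i) to choose, for each $k$, data which are within $1/k$ of
$(Z^k,p^k_0)$ and whose hull has a law within $1/k$ of the law of
$\Gamma^k$. These data approximate $(Z,p_0)$, and (i) applies again.
\end{proof}

\section{Gaussian Free Field and First Passage Sets}\label{sec:GFF}

\subsection{Characterization of a first passage set}

For an open set $D\subset\H$, the zero-boundary GFF $H_D$ is the centered
Gaussian distribution for which $(H_D,f)$ has variance
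\[
E_D(f)=\iint f(z)G_D(z,z')f(z')\,dz\,dz' .
\]
Here $G_D(z,z')=0$ unless $z$ and $z'$ lie in the same component of $D$.
We use the following case of \cite[Theorem 4.3]{ALS20a}; see also
\cite[Theorem 3.5]{ALS20b}.

\begin{thm}[Aru--Lupu--Sep\'ulveda]\label{thm:ALS}
Let $D$ be $\H$ or a Jordan domain. Let $u\ge0$ be a bounded harmonic
function on $D$ whose boundary values are constant on each of finitely many
arcs, and let $h=H_D+u$. Consider couplings of $h$ with a closed connected
set $A\supset\partial D$ of zero area and a positive measure $\nu$ on $D$
carried by $A$, such that, given $(A,\nu)$, the field $h-\nu$ is a
zero-boundary GFF on $D\setminus A$.
Such a coupling exists, and the law of $(h,A)$ is the same for all of them.
\end{thm}

This set is the FPS $\A(D,u)$. Its law is conformally invariant.

\subsection{SLE(4) curves and bubbles}

Let $h$ be a GFF on $\H$ with boundary values $\pi\mathbf 1_{[a,b]}$.
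Schramm and Sheffield \cite{SS13} coupled $h$ with a chordal SLE(4) curve
from $a$ to $b$. Given the curve, $h$ consists of independent GFFs, with
boundary value $\pi$ in the bounded complementary domain $U_{a,b}$ and $0$
in the unbounded one. Taking the FPS in $U_{a,b}$ gives a coupling as in
Theorem~\ref{thm:ALS}. Hence, as in the construction of \cite{ALS20a},
\begin{equation}
\A(\H,\pi\mathbf 1_{[a,b]})\overset{\rm law}{=}\A(U_{a,b},\pi)\cup\hR .
\label{level}
\end{equation}

The SLE(4) \emph{bubble measure} \cite{SW12,Zha22} is a scale-covariant,
$\sigma$-finite measure on simple loops in $\H\cup\{0\}$ rooted at $0$.
Up to a constant, it is the limit as $\delta\to0$ of $\delta^{-1}$ times
the law of SLE(4) from $-\delta$ to $\delta$. The convergence is weak
convergence of curves modulo reparametrization, after restriction to curves
which leave a fixed disc around $0$.
Condition this measure on the half-plane capacity being larger than one,
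and rescale the loop to have capacity one. We call the result the
\emph{SLE(4) bubble of capacity one}. It is the limit in law of SLE(4) from
$-\delta$ to $\delta$, conditioned and rescaled in the same way.

\section{Gaussian Free Fields Coupled with the Dyson Superprocess}
\label{sec:coupling}

\subsection{Martingales and the Green's function}

Let $\mu$ be a Dyson superprocess as in Theorem~\ref{thm:A}, and let
$\Gamma$ be its trace. By Lemma~\ref{lem:dis}, the results of
Section~\ref{sec:LE} apply. The local martingales \eqref{MP} define an
orthogonal martingale measure \cite[Section II.5]{Per02}.
In capacity time we denote it by $M(dx,ds)$; its intensity is $p_s(dx)\,ds$.
Put
\[
u_s(z)=Z_sv_s(z)\quad(s<\sigma_z),\qquad P_s^z=0\quad(s\ge\sigma_z).
\]
In particular, $u_0(z)=\int\Im z\,|z-x|^{-2}\mu_0(dx)$.

\begin{lem}\label{lem:u}
For fixed $z\ne z'$ in $\H$, almost surely,
\begin{gather}
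du_s(z)=\int P^z_s(x)\,M(dx,ds),\qquad
\lim_{s\uparrow\sigma_z}u_s(z)=0,\label{du}\\
2\int_0^\zeta p_s(P^z_sP^{z'}_s)\,ds
=G_\H(z,z')-G_{\H\setminus\Gamma}(z,z').\label{dG}
\end{gather}
\end{lem}

\begin{proof}
In the original time, $u=-\Im S_{\mu_t}(g_t(z))$. Its drift cancels exactly
as in Lemma~\ref{lem:mart}. The limit in \eqref{du} follows from
\eqref{theta}, because $u_s^2\le\theta_s$.

For \eqref{dG}, suppose $\sigma_z\le\sigma_{z'}$. As $s\uparrow\sigma_z$,
$(D_s,z)$ converges to $(O_z,z)$. So $G_{D_s}(z,z')$ tends to
$G_{O_z}(z,z')$ if $z'\in O_z$, and to $0$ otherwise.
By Proposition~\ref{prop:haus}(ii), this limit is
$G_{\H\setminus\Gamma}(z,z')$. Now integrate \eqref{had}.
\end{proof}

\subsection{The coupling}

The last step of the next proof is the characteristic-function argument of
\cite{KK21}. We run it until extinction, without stopping when the hull
meets the test function. Since $u$ ends at zero almost everywhere, the mean
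of the field must then be carried by a measure on $\Gamma$.

\begin{prop}\label{prop:coupling}
There is a random positive Radon measure $\nu$ on $\H$, carried by
$\Gamma$, with the following property. Let $H_{\H\setminus\Gamma}$ be,
given the superprocess, a zero-boundary GFF on $\H\setminus\Gamma$. Then
\[
\nu+H_{\H\setminus\Gamma}\overset{\rm law}{=}H_\H+\sqrt2\,u_0 .
\]
\end{prop}

\begin{proof}
For real $f\in C_c^\infty(\H)$, put $P_s^f(x)=\int f(z)P^z_s(x)\,dz$ and
\[
X_s(f)=(u_0,f)+\int_0^s\!\!\int P^f_a(x)\,M(dx,da).
\]
By \eqref{dG} and Fubini's theorem,
\begin{equation}
2\langle X(f)\rangle_\zeta=E_\H(f)-E_{\H\setminus\Gamma}(f)\le E_\H(f).
\label{dE}
\end{equation}
The same bound holds for $|f|$.

We first show that $X_\zeta$ is a positive measure on $\Gamma$. Let
\[
\tau_\delta(z)=\sigma_z\wedge\inf\{s:r_s(z)\le\delta\},\qquad
u^\delta(z)=u_{\tau_\delta(z)}(z)\ge0,
\]
where $u_{\sigma_z}$ denotes the left limit.
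By \eqref{had}, the quadratic variation of $u(z)$ up to $\tau_\delta(z)$ is
at most $\frac12\log^+(r_0(z)/\delta)$. The stochastic Fubini theorem
therefore gives
\[
(u^\delta,f)=(u_0,f)+\int_0^\zeta\!\!\int
\Big(\int f(z)P^z_s(x)\mathbf 1_{s<\tau_\delta(z)}\,dz\Big)M(dx,ds).
\]
As $\delta\to0$, the integrand tends to $P_s^f(x)$ and is dominated by
$P_s^{|f|}(x)$. Hence $(u^\delta,f)\to X_\zeta(f)$ in $L^2$.
Take a subsequence along which this holds almost surely for a countable
dense family of $f$. The positive measures $\sqrt2\,u^\delta(z)\,dz$ then
converge vaguely to a Radon measure $\nu$, and
$\nu(f)=\sqrt2X_\zeta(f)$ almost surely for each $f$.
For almost every $z$ with $\operatorname{dist}(z,\Gamma)>\delta$ we have
$r_*(z)>\delta$, and so $u^\delta(z)=0$ by \eqref{du}.
Thus $\nu$ is carried by $\Gamma$.

By \eqref{dE}, $\exp\{\ii\sqrt2X_s(f)+\langle X(f)\rangle_s\}$ is a bounded
martingale. Therefore
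\begin{align*}
\E\,e^{\ii(\nu+H_{\H\setminus\Gamma},f)}
&=\E\,e^{\ii\sqrt2X_\zeta(f)-E_{\H\setminus\Gamma}(f)/2}\\
&=e^{-E_\H(f)/2}\,\E\,e^{\ii\sqrt2X_\zeta(f)+\langle X(f)\rangle_\zeta}
=e^{\ii\sqrt2(u_0,f)-E_\H(f)/2}.\qedhere
\end{align*}
\end{proof}

\subsection{Scaling limits of forests and trees}

\begin{thm}\label{thm:main}
\begin{enumerate}
\item[(i)] Suppose $\mu_0^\e\to\mu_0\ne0$ weakly, with uniformly bounded
supports. Then $\cT^\e\cup\hR$ converges in law to the trace $\Gamma$ of
the Dyson superprocess starting from $\mu_0$.
\item[(ii)] If $\mu_0=\rho(x)\,dx$ for a step function $\rho$, then
$\Gamma$ has the law of $\A(\H,\sqrt2\,\pi\rho)$.
For $\rho=2^{-1/2}\mathbf 1_{[a,b]}$, its outer boundary in $\H$ is a
chordal SLE(4) from $a$ to $b$.
\item[(iii)] The tree with $n$ leaves converges as stated in
Theorem~\ref{thm:B}.
\end{enumerate}
\end{thm}

\begin{proof}
(i) By Donsker's theorem, the rescaled walk $W^\e$ and its duration
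converge jointly to a stopped Brownian motion and its lifetime.
Realize this convergence almost surely. Then apply
Proposition~\ref{prop:haus}(i) conditionally on the walks, and use
Lemma~\ref{lem:dis}.

(ii) The function $\sqrt2\,u_0$ is bounded and harmonic, with boundary
values $\sqrt2\,\pi\rho$. By Propositions~\ref{prop:haus}(ii) and
\ref{prop:coupling}, the pair $(\Gamma,\nu)$ satisfies the hypotheses of
Theorem~\ref{thm:ALS}. The last assertion is \eqref{level}.

(iii) A tree with $n$ leaves has $J=2n-1$ jumps, so the conditioning
concerns only the walk. By Kaigh's theorem \cite{Kai76}, the rescaled walk
converges to the normalized Brownian excursion $\mathbf e$.
By Proposition~\ref{prop:haus}(i), $\cT^\e\cup\hR$ converges in law to the
trace $\Gamma^{\mathbf e}$ of the $(\mathbf e,\delta_0)$-process.

To identify this trace, start the Dyson superprocess from
$2^{-1/2}\mathbf 1_{[-\delta,\delta]}\,dx$, condition on $\zeta>1$, and put
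$\Gamma_\delta=\zeta^{-1/2}\Gamma$. We compute the limit of
$\Gamma_\delta$ as $\delta\to0$ in two ways.

By Lemma~\ref{lem:dis} and scaling, $\Gamma_\delta$ is the trace associated
with the function $s\mapsto\zeta^{-1/2}Z_{\zeta s}$ and the uniform
distribution on $[-\delta\zeta^{-1/2},\delta\zeta^{-1/2}]$.
Given $\zeta$, this function is a three-dimensional Bessel bridge of
duration one from $\delta\sqrt{2/\zeta}$ to $0$. It converges in law to
$\mathbf e$. By Proposition~\ref{prop:haus}(iii),
$\Gamma_\delta\to\Gamma^{\mathbf e}$ in law.

On the other hand, $\zeta$ is the half-plane capacity of the SLE(4) curve
in (ii). By \eqref{level}, $\Gamma_\delta$ has the law of
$\A(U_\delta,\pi)\cup\hR$, where $U_\delta$ is the domain under the
conditioned and rescaled curve. These curves converge in law to the bubble
of capacity one, and we may assume that they converge almost surely.
By Rad\'o's theorem \cite[Theorem 2.11]{Pom92}, suitably normalized
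conformal maps $\psi_\delta$ from the unit disc $\mathbb D$ onto $U_\delta$
converge uniformly on $\overline{\mathbb D}$ to a conformal map $\psi$
onto $U$. For an independent FPS $\A=\A(\mathbb D,\pi)$, we get
$\psi_\delta(\A)\to\psi(\A)$ in the Hausdorff metric.
By conformal invariance, $\Gamma_\delta\to\A(U,\pi)\cup\hR$ in law.
\end{proof}

\begin{rem}\label{rem:scope}
The models of \cite{HM25} have two further parameters. One is the ratio of
the repulsion strength to the Loewner weight, which fixes the branching
angles. The other is an inverse temperature $\beta$ for an additional
Brownian motion of the particles. Theorem~\ref{thm:A} concerns only the
limiting driving measure and depends on neither. For $\beta=\infty$ and any
fixed ratio, Proposition~\ref{prop:conv} gives Carath\'eodory convergence of
the Loewner chains along the full sequence, for forests and for conditioned
trees. The Hausdorff convergence and the identification of the limit are
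proved only for ratio one and $\beta=\infty$, which is
\eqref{gas}--\eqref{LE}. At this ratio the Loewner flow is the
characteristic flow of the Burgers drift \eqref{burgers}. For other ratios
the cancellation in Lemma~\ref{lem:mart} fails, and we do not know the law
of the limiting hull.
\end{rem}

\begin{rem}
Without branching, the Burgers equation for the Dyson model goes back to
\cite{RS93}, and the many-slit Loewner chain has a deterministic limit
\cite{dMS16,HK18}. The use of Theorem~\ref{thm:ALS} to identify a scaling
limit follows \cite{ALS20b}, where the approximating sets are first passage
sets of a GFF on a metric graph. In the model studied here the discrete
system contains no field, and the GFF appears only in the limit.
\end{rem}

\end{document}
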